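\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Ql}{\overline{\mathbf{Q}}_\ell}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\ff}{\mathsf{f}}
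\newcommand{\hh}{\mathsf{h}}
\newcommand{\wt}{\widetilde}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spr}{Spr}
\DeclareMathOperator{\Den}{Den}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\GL}{GL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title[Higher Siegel--Weil: arbitrary coweights]{Higher Siegel--Weil formula for unitary groups:\\ arbitrary coweights and tautological classes}
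\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the arithmetic volume of every non-singular special cycle, of any rank $m\le n$, on the moduli stack of rank $n$ Hermitian shtukas with $r$ legs of arbitrary signatures, against an arbitrary cohomology class of the Hecke stack. It is obtained from a Fourier coefficient of the Siegel--Eisenstein series on $U(m,m)$ by applying, at $s=(n-m)/2$, a differential operator of order at most $r$ which is independent of the cycle. The higher Siegel--Weil formula of Feng--Yun--Zhang is the case $m=n$ in signature $(n-1,1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For the dual pair $(U(n),U(m,m))$, the Siegel--Weil formula (\cite{Weil}; see \cite{Xiong} for function fields) identifies an average of theta series with the value at $s=(n-m)/2$ of an Eisenstein series, namely the one induced from the contribution of the zero vector. On Shimura varieties it computes volumes of special cycles, and Kudla \cite{Kudla} proposed that the first derivative should compute their arithmetic volumes. For non-singular terms with $m=n$ this is the Kudla--Rapoport conjecture \cite{KR}, now a theorem of Li and Zhang \cite{LZ}.

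Over function fields, Feng, Yun and Zhang \cite{FYZ} showed that for $m=n$ the $r^{\rm th}$ central derivative of a non-singular Fourier coefficient is the degree of a special $0$-cycle on the stack of Hermitian shtukas with $r$ legs of signature $(n-1,1)$. Virtual classes for $m<n$ were constructed in \cite{FYZ2}. In the same signature, Feng, Howard and Mkrtchyan \cite{FHM} intersected the non-singular cycles of rank $m=n-1$ with a product of tautological divisors, and deduced the formula for Fourier coefficients of corank one. At the other end, $m=0$, volumes of the stacks of shtukas themselves were defined and computed in \cite{FYZ3} for minuscule coweights, and by Wang and Wei \cite{WW} for all coweights of split semisimple groups.

Here we treat the non-singular terms for every rank $m$, every signature and every tautological class. In this generality the volume is no longer a single derivative. It is a combination of derivatives, and as in the classical formula the combination is dictated by the zero vector.

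\subsection{Statement of main result}

Let $X$ be a smooth projective curve of genus $g$ over $\F_q$, with $q$ odd. Let $\nu\colon X'\to X$ be an \'etale double cover with involution $\sigma$ and quadratic character $\eta$, and assume that $X'$ is geometrically connected. Write $\cF^\vee$ for the Serre dual of a vector bundle $\cF$ on $X'$, and $\Bun_n$ for the stack of rank $n$ bundles with a Hermitian isomorphism $\cF\cong\sigma^*\cF^\vee$.

\subsubsection{Special cycles}
Let $\bb=(b_1,\dots,b_r)$ with $r\ge0$ and $1\le b_i\le n$. The Hecke stack $\Hk^\bb$ classifies points $x'_1,\dots,x'_r$ of $X'$ and chains
\[
\cF_0\supset\cF_1^\flat\subset\cF_1\supset\cdots\supset\cF_r^\flat\subset\cF_r,\qquad \cF_i\in\Bun_n,
\]
compatible with the Hermitian forms, such that
\[
\cP_i=\cF_{i-1}/\cF_i^\flat\qquad\text{and}\qquad\cL_i=\cF_i/\cF_i^\flat
\]
are locally free of rank $b_i$ on the graphs of $x_i'$ and of $\sigma x_i'$ respectively. Identifying $\cF_r$ with the Frobenius twist of $\cF_0$ gives the stack $\Sht^\bb$ of shtukas whose $i^{\rm th}$ leg has signature $(n-b_i,b_i)$. It is empty if $\sum b_i$ is odd, so \emph{we assume that $\sum b_i$ is even}. The stack considered in \cite{FYZ,FHM} is the one with $\bb=(1,\dots,1)$.

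Let $\cE$ be a vector bundle on $X'$ of rank $m$, with $1\le m\le n$, and let $a\colon\cE\to\sigma^*\cE^\vee$ be an injective Hermitian map. Put
\[
k=n-m,\qquad d=2m(g-1)-\deg\cE,\qquad N=\sum_{i=1}^r\bigl(b_i(k-b_i)+1\bigr).
\]
The special cycle $\cZ^\bb_\cE(a)$ classifies shtukas together with compatible maps $\cE\to\cF_i$ that induce the form $a$. Its virtual dimension is $N$.

\subsubsection{Volumes}
Let $\alpha\in\rH^{2N}(\Hk^\bb)(N)$. For $k\ge2$ the special cycles are in general not proper, and we define the integral of $\alpha$ over them by the Lefschetz formula, following \cite{FYZ3}. Let $\cM_a$ be the stack of pairs $(\cF,t)$ with $\cF\in\Bun_n$ and $t\colon\cE\to\cF$ inducing $a$. Then $\cZ^\bb_\cE(a)$ is the intersection of a Hecke correspondence on $\cM_a$ with the graph of Frobenius. Together with $\alpha$, the correspondence defines an operator ${}_c\Gamma_\alpha$ (\S\ref{ss:vol}), and we set
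\begin{equation}\label{eq:vol}
\vol(\cZ^\bb_\cE(a),\alpha)=\sum_j(-1)^j\Tr\bigl({}_c\Gamma_\alpha\circ\Fr,\ \rH^j_c(\cM_a)\bigr).
\end{equation}
For $m=n$, $\bb=(1,\dots,1)$ and $\alpha=1$, this is the degree of the special $0$-cycle, by \cite[\S11]{FYZ}. With $\Bun_n$ in place of $\cM_a$, it is the volume $\vol(\Sht^\bb,-)$ of \cite{FYZ3}.

The zero map $\cE\to\cF_i$ contributes an Euler class on $\Sht^\bb$ to the theta series (compare \cite{FYZ2}). Its volume against $\alpha$ is a polynomial in $\deg\cE$ of degree at most $r$:
\begin{equation}\label{eq:P}
P_\alpha(\deg\cE):=\vol\Bigl(\Sht^\bb,\ \alpha\cdot\prod_{i=1}^rc_{mb_i}\bigl(\cE^*|_{\sigma x_i'}\otimes\cL_i\bigr)\Bigr).
\end{equation}

\subsubsection{The main result}
Fix an unramified Hecke character $\chi$ of $X'$ whose restriction to the id\`eles of $X$ is $\eta^n$. Let $E_a(\cE,s)$ be the $(\cE,a)$-Fourier coefficient of the unramified Siegel--Eisenstein series on $U(m,m)$ attached to $\chi$, with the conventions of \cite[\S2]{FYZ}. Write $\partial_s=(\log q)^{-1}\,\partial/\partial s$.

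\begin{thm}\label{th:main}
Let $1\le m<n$, let $\bb$ be as above, and let $\alpha\in\rH^{2N}(\Hk^\bb)(N)$ be any class. For every $\cE$ of rank $m$ and every injective Hermitian map $a$, the series \eqref{eq:vol} and \eqref{eq:P} converge absolutely, and
\begin{equation}\label{eq:main}
\vol(\cZ^\bb_\cE(a),\alpha)=\frac{q^{-\frac n2\deg\cE}}{\chi(\det\cE)}\cdot P_\alpha(\partial_s)\,E_a(\cE,s)\Big|_{s=\frac{n-m}2}.
\end{equation}
For $m=n$, $\bb=(1,\dots,1)$ and $\alpha=1$, the same holds with the right side divided by $2$.
\end{thm}

When $m=n$, every other $\bb$ has $N<0$. The class $\alpha$ need not be a product over the legs. It may be a power of the Hodge class $\sum c_1(\cP_i)$, or it may confine the legs to any subvariety of $(X')^r$. By letting legs collide we obtain the formula for arbitrary dominant coweights (Corollary \ref{c:coweights}). The polynomial $P_\alpha$ is given by a finite residue formula, see \eqref{eq:PPi} and \eqref{eq:Pij}.

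For products of characteristic classes we evaluate \eqref{eq:main} in closed form (Theorem \ref{th:product}). We state one case here, in which the formula of \cite{FYZ} keeps its exact shape. Define the normalized coefficient
\begin{equation}\label{eq:Etilde}
\wt E_a(\cE,s)=\chi(\det\cE)^{-1}q^{(s-\frac m2)\deg\cE+m^2(g-1)}\prod_{j=1}^mL(j+2s,\eta^{j+k})\cdot E_a(\cE,s).
\end{equation}
Fix a square root of $\omega_X$, which exists by \cite[Remark 6.2]{FYZ}, and let $\cH_i$ be the kernel of $\cF_{i-1}|_{x_i'}\to\cP_i$, twisted by $\nu^*\omega_X^{-1/2}$. Put $M_0=1$, and $M_k=2q^{k^2(g-1)}\prod_{j=1}^kL(j,\eta^j)$ for $k\ge1$.

\begin{thm}\label{th:pure}
Let $1\le m\le n$ and suppose that $b_i\le\max(k,1)$ for all $i$. Then
\[
\vol\Bigl(\cZ^\bb_\cE(a),\ \prod_{i=1}^rc_{k-b_i+1}(\cH_i^*)\,c_{k-b_i}(\cH_i^*)^{b_i-1}\Bigr)=M_k\,q^{kd}\,\partial_s^r\Big|_{s=0}\Bigl(q^{ds}\wt E_a\bigl(\cE,s+\tfrac k2\bigr)\Bigr).
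\]
\end{thm}

For $k=0$ the class is $1$, and this is \cite[Theorem 1.1]{FYZ}. The off-center formula of \cite{FHM} corresponds to Theorem \ref{th:main} with $k=1$, $\bb=(1,\dots,1)$ and $\alpha=\prod c_1(\cL_i)$.

\begin{remark}
We do not treat singular $a$, apart from the term \eqref{eq:P}. Like \cite{FHM}, we also leave out the geometrically disconnected covers, which are allowed in \cite{FYZ}. For these, $\cM_a$ has infinitely many geometric components as soon as $m<n$.
\end{remark}

\subsection{Method of proof}

As in \cite{FYZ,FHM}, we view $\cM_a$ as a fiber of a Hitchin-type map $f\colon\cM\to\cA$. From \cite{FYZ} we take the expression of local densities through Springer sheaves (\S\ref{s:Eis}). There are then three steps.

\subsubsection{Step (1)} We show that the perverse cohomology sheaves of $Rf_!\Ql$ have full support (\S\ref{s:Hitchin}). For $k=0$ this follows from smallness \cite{FYZ}, and for $k=1$ it follows from the support theorem of \cite{FHM}. We use a stratification of $\cM$ that exists \'etale locally on $\cA$ and works for all $k$.

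\subsubsection{Step (2)} We compute the Hecke operators on the cohomology of a generic fiber exactly (\S\ref{s:Hecke}). This cohomology is $\rH^*(\Bun_k)\otimes(\Ql^2)^{\otimes d}$, and the operators act on the second factor through $\mathfrak{sl}_2$.

\subsubsection{Step (3)} We compare their traces with \eqref{eq:P}. For general $\alpha$ the individual legs do not preserve cohomological degree, so the trace cannot be read off from eigenvalues at each leg. Instead we write both traces as residues (\S\ref{s:res}). The denominators of these residues in consecutive ranks differ by a matrix whose principal minors are derivatives of the inverse of an $L$-function. The $L$-factors of the Eisenstein series arise from these minors.

\subsection{Notation}

Cohomology is geometric, with coefficients in $\Ql\cong\mathbf C$, and we use the six operations of \cite{LiuZheng}. We trivialize Tate twists and write $\sF$ for the Frobenius pullback on untwisted cohomology. Thus $\sF$ multiplies the class of a codimension $j$ cycle defined over $\F_q$ by $q^j$. The alternating sum of traces on a graded space is denoted $\Str$. We write $\xi\in\rH^2(X')$ for the class of a point, and $\zeta_i$ for the pullback of $\zeta\in\rH^*(X')$ along the $i^{\rm th}$ leg.

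\part{The analytic side}

\section{Fourier coefficients and Springer sheaves}\label{s:Eis}

\subsection{Local densities}
Let $\Herm_{2d}$ be the stack of Hermitian torsion sheaves of length $2d$ on $X'$ \cite[\S4]{FYZ}. The sheaf $\cQ=\coker(a)=\bigoplus_{v\in|X|}\cQ_v$ is an $\F_q$-point of it. Its divisor is $\nu^*D_a$ for an effective divisor $D_a$ of degree $d$ on $X$. In terms of the density polynomials $\Den_v$ of \cite[\S5.1]{FYZ},
\begin{equation}\label{eq:Den}
\wt E_a(\cE,s)=\prod_v\Den_v\bigl(\eta(v)^kq_v^{-2s},\cQ_v\bigr).
\end{equation}
For even $k$ this is \cite[Theorems 2.8 and 5.1]{FYZ}, whose proof factors $E_a$ into local Whittaker functions. At a split place these do not depend on $\chi$. At an inert place the inducing character depends only on $\chi_v(\varpi_v)q_v^{-2s}=(-1)^nq_v^{-2s}$. So a change in the parity of $k$ replaces $q_v^{-2s}$ by $\eta(v)q_v^{-2s}$ in each local factor, which gives \eqref{eq:Den} for odd $k$.

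\subsection{Springer sheaves}
Let $W_d=\{\pm1\}^d\rtimes S_d$. Over the open substack of $\Herm_{2d}$ where the divisor $D$ on $X$ is multiplicity-free, the tuples $(y_i)\in(X')^d$ with $\sum\nu(y_i)=D$ form a $W_d$-torsor. For a representation $\rho$ of $W_d$, let $\Spr[\rho]$ be the middle extension of the associated local system, placed in degree $0$. For irreducible $\rho$, its stalks are summands of the cohomology of disjoint unions of products of type A Springer fibers \cite[\S\S4.2--4.4]{FYZ}. Hence they are pure of weight $j$ in degree $j$ \cite{HS}.

The number $\Theta_a(\rho)=\Str(\Fr,\Spr[\rho]_\cQ)$ is linear in the character of $\rho$. We regard $\Theta_a$ as a linear form on class functions of $W_d$. Let $\mathrm{sg}_i\colon W_i\to\{\pm1\}$ be the product of the $i$ signs, and put
\begin{equation}\label{eq:V}
V_i=\Ind_{W_i\times W_{d-i}}^{W_d}\bigl(\mathrm{sg}_i^{k+1}\boxtimes\mathbf 1\bigr),\qquad V=\bigoplus_{i=0}^dV_i .
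\end{equation}

\begin{prop}\label{p:Eis}
We have $\wt E_a(\cE,s)=\sum_{i=0}^d\Theta_a(V_i)\,q^{-2is}$.
\end{prop}

\begin{proof}
For even $k$, \cite[Theorem 5.3 and Proposition 12.3]{FYZ} state that
\begin{equation}\label{eq:FYZ}
\sum_i\Str(\Fr,\Spr[V_i]_\cQ)\,T^i=\prod_v\Den_v(T^{\deg v},\cQ_v)
\end{equation}
for every $d$ and every $\cQ\in\Herm_{2d}(\F_q)$. We deduce the odd case from this; it is also the subject of \cite[\S10]{FHM}.

Consider the stack of pairs $(\cQ,D_1)$, where $D_1$ is a subdivisor of the divisor of $\cQ$ on $X$. It is finite flat over $\Herm_{2d}$, and \'etale over the multiplicity-free locus. Let $\iota(\cQ,D_1)$ be the trace function of its intersection complex, normalized to be generically $\Ql$ in degree $0$. The function $\eta(D_1)$ comes from a rank one local system on the symmetric powers of $X$. Finite direct image commutes with middle extension, so for either parity of $k$ the left side of \eqref{eq:FYZ} is $\sum_{D_1}\eta(D_1)^{k+1}\iota(\cQ,D_1)T^{\deg D_1}$.

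Direct sum of pairs with disjoint supports is an \'etale map. Hence $\iota$ is multiplicative, and the sum equals
\[
\prod_v\ \sum_{j}\eta(v)^{j}\,\iota(\cQ_v,jv)\,\bigl(\eta(v)^kT^{\deg v}\bigr)^j .
\]
By \eqref{eq:FYZ} applied to $\cQ_v$, the factor at $v$ is $\Den_v(\eta(v)^kT^{\deg v},\cQ_v)$. Now use \eqref{eq:Den}.
\end{proof}

\part{The geometric side}

\section{Special cycles and their volumes}

From now on we twist all bundles by $\nu^*\omega_X^{-1/2}$. Hermitian forms then take values in $\cO_{X'}$, and we write $\cE^\dagger=\sigma^*\cE^*$. The twisted bundle $\cE$ has $c_1(\cE)=-d\xi$. The symbol $\deg\cE$ continues to mean the degree before twisting.

\subsection{The operators}\label{ss:vol}
Fix $d$. Let $\cA$ be the stack of pairs $(\cE,a)$ with $a$ fiberwise injective. It is smooth over $\Herm_{2d}$ \cite[Proposition 8.12]{FYZ}. Let $f\colon\cM\to\cA$ classify in addition $\cF\in\Bun_n$ and $t\colon\cE\to\cF$ with $t^\dagger t=a$. Let $\Hk^\bb_\cM$ classify points of $\cA\times\Hk^\bb$ with such maps $t_i\colon\cE\to\cF_i$, where $t_{i-1}$ and $t_i$ come from a single map to $\cF_i^\flat$. The projections $p_0,p_r\colon\Hk^\bb_\cM\to\cM$ are proper and representable.

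The stack $\Hk^\bb\times_{p_r,\Bun_n}\cM$ is smooth and proper over $\cM$. Inside it, $\Hk^\bb_\cM$ is cut out by the vanishing of $\cE|_{\sigma x_i'}\to\cL_i$, successively for $i=r,\dots,1$. The localized Euler classes of these sections, followed by the trace map, give a Gysin map $Rp_{r*}\Ql[2N]\to\Ql$, compatible with base change on $\cM$. We obtain an endomorphism
\[
{}_c\Gamma_\alpha=p_{r*}\bigl(\alpha\cdot p_0^*(-)\bigr)
\]
of $Rf_!\Ql$. Its stalk at $(\cE,a)$ is the operator in \eqref{eq:vol}.

On a smooth fiber, or on $\Bun_n$ (the case $m=0$), let $\Gamma_\alpha=p_{0*}(\alpha\cdot p_r^!(-))$ be the transpose of ${}_c\Gamma_\alpha$ under Poincar\'e duality. This operator on ordinary cohomology makes sense for $\alpha$ of any degree. The Gysin map is the composite of those for the single steps, so
\begin{equation}\label{eq:compose}
\Gamma_{\alpha_1\cdots\alpha_r}=\Gamma_{\alpha_1}\circ\cdots\circ\Gamma_{\alpha_r}
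\end{equation}
when $\alpha_i$ is pulled back from the $i^{\rm th}$ step.

Let $j\colon\cY\to\Hk^\bb$ be a map such that $p_r\circ j$ is smooth and projective. Pulling the sections back to $\cY$, we can attach operators and volumes to classes $\beta$ on $\cY$ in the same way. By the projection formula,
\begin{equation}\label{eq:proj}
{}_c\Gamma_\beta={}_c\Gamma_{j_*\beta}\qquad\text{and}\qquad P_\beta=P_{j_*\beta}.
\end{equation}

\begin{lemma}\label{l:reduce}
It suffices to prove Theorem \ref{th:main} for $\bb=(1,\dots,1)$.
\end{lemma}

\begin{proof}
Let $j\colon\cY\to\Hk^\bb$ be the bundle of complete flags in $\cL_1,\dots,\cL_r$. A flag in $\cL_i$ factors the $i^{\rm th}$ step into $b_i$ modifications of signature $(n-1,1)$ with the same leg. This gives $j'\colon\cY\to\Hk^{(1,\dots,1)}$. Euler classes, localized or not, are multiplicative for the filtered bundles $\cE^*\otimes\cL_i$. So $j$ and $j'$ give rise to the same constructions on $\cY$. Choose $\beta$ with $j_*\beta=\alpha$. By \eqref{eq:proj}, the theorem for $\alpha$ is the theorem for $j'_*\beta$.
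\end{proof}

By duality $\cL_i\cong\cP_i^*\otimes\omega_{X'}^{-1}|_{x_i'}$. As $\sum b_i$ is even, the Euler class in \eqref{eq:P} is therefore
\[
\eu_\lambda:=\prod_{i=1}^r\prod_z\bigl(z^m+\lambda\xi_iz^{m-1}\bigr)\qquad\text{at}\quad\lambda=4m(g-1)-d=\deg\cE+2m(g-1),
\]
where $z$ runs over the Chern roots of $\cP_i$. Since $\Bun_n$ is smooth of dimension $n^2(g-1)$, we get
\begin{equation}\label{eq:PPi}
P_\alpha\bigl(\lambda-2m(g-1)\bigr)=2q^{n^2(g-1)}\,\Pi_\alpha(\lambda),\qquad
\Pi_\alpha(\lambda):=\tfrac12\Str\bigl(\sF^{-1}\Gamma_{\alpha\eu_\lambda},\rH^*(\Bun_n)\bigr).
\end{equation}

\subsection{Cohomology of $\Bun_n$}
For $j\ge1$ choose a homogeneous basis $B_j$ of Frobenius eigenvectors for the $(-1)^j$-eigenspace of $\sigma$ on $\rH^*(X')$. For odd $j$ it lies in $\rH^1$; for even $j$ we include $1$ and $\xi$ in it. Let $\Delta$ and $\Delta^\sigma$ be the diagonal and the graph of $\sigma$ in $X'\times X'$. Then
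\[
\Delta+(-1)^j\Delta^\sigma=2\sum_{\zeta\in B_j}\zeta\otimes\zeta^\vee,
\]
where $\{\zeta^\vee\}$ is the dual basis, normalized by $\zeta^\vee\zeta=\xi$.

Let $\cF$ be the universal bundle on $X'\times\Bun_n$. Put $C_j=c_j(\cF^*)$, and let $\psi_j$ be the $j^{\rm th}$ power sum of the Chern roots of $\cF$. Since $\sigma^*\cF\cong\cF^*$, we may write $\psi_j=\sum_{\zeta\in B_j}\zeta\,u_{j,\zeta}$. Let $R_l$ be the free graded-commutative algebra on the symbols $u_{j,\zeta}$ with $j\le l$, so that $R_0\subset R_1\subset\cdots$.

For $n\ge1$ the stack $\Bun_n$ has two geometric components. They are distinguished by $\det\cF\in\Bun_1$, and are interchanged by a modification with $b=1$ (see \cite[\S6.3]{FYZ}). Let $\theta\in\rH^0(\Bun_n)$ be $1$ on the neutral component and $-1$ on the other. The Atiyah--Bott formula states that
\begin{equation}\label{eq:AB}
\rH^*(\Bun_n)=R_n\oplus\theta R_n .
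\end{equation}
It is proved for reductive group schemes in \cite{FYZ3}. It also follows from the case of $SU(n)$ \cite{GL}, \cite[\S19]{Gai}. Indeed, the tensor product map from $\Bun_{SU(n)}\times\Bun_1^0$ to a component of $\Bun_n$ is a base change of multiplication by $n$ on $\Bun_1^0$, so pullback along it is injective.

We have $\sF u_{j,\zeta}=c_{j,\zeta}u_{j,\zeta}$, where $q^j/c_{j,\zeta}$ is the Frobenius eigenvalue of $\zeta$. Thus $|c_{j,\zeta}|=q^{j-|\zeta|/2}>1$, where $|\zeta|$ is the degree. For a subset $B\subset B_j$ put
\begin{equation}\label{eq:Z}
Z_{j,B}(s)=\prod_{\zeta\in B}\bigl(1-q^{-2s}/c_{j,\zeta}\bigr)^{(-1)^{|\zeta|}},\qquad\text{so that}\qquad Z_j:=Z_{j,B_j}=L(j+2s,\eta^j)^{-1}.
\end{equation}

\subsection{One leg}
On $\Hk^{(1)}$ let $x=c_1(\cP)$. In the Grothendieck group of $X'\times\Hk^{(1)}$ we have
\[
[\cF_1]=[\cF_0]+[\cP(-\Delta)]-[\cP]+[\cP^*(\Delta^\sigma)]-[\cP^*],
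\]
the second coordinate of $\Delta$ and $\Delta^\sigma$ being the leg. We regard $\rH^*(\Hk^{(1)})$ as an $R_n$-algebra through $p_0$. Then $p_1^*$ is given by the homomorphism $T\colon R_n\to\rH^*(X')[x]\otimes R_n$ defined by
\begin{equation}\label{eq:T}
T\psi_j=\psi_j+(x-\Delta)^j-x^j+(\Delta^\sigma-x)^j-(-x)^j .
\end{equation}
It is a translation: $Tu_{j,\zeta}-u_{j,\zeta}$ lies in $\rH^{\ge2-|\zeta|}(X')[x]$. Put
\[
Q_j=Q_j(x)=x^j+C_1x^{j-1}+\dots+C_j\ \in\ \rH^*(X')[x]\otimes R_j,
\]
the Chern classes being taken at the leg. By \eqref{eq:T}, $T$ multiplies $\sum C_jz^j$ by $1+\frac{\Delta z}{1-xz}-\frac{\Delta^\sigma z}{1+xz}$ modulo $z^{n+1}$. Equivalently,
\begin{equation}\label{eq:TC}
TC_j=C_j+\bigl(\Delta+(-1)^j\Delta^\sigma\bigr)Q_{j-1}\qquad(1\le j\le n).
\end{equation}

Let $\oint$ denote the following operation: expand in powers of $x^{-1}$, take the coefficient of $x^{-1}$, and integrate over $X'$. Through $p_0$, the stack $\Hk^{(1)}$ is the bundle of rank one quotients of $\cF$ over $X'\times\Bun_n$. Hence on $\rH^*(\Bun_n)$ we have
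\begin{equation}\label{eq:GammaBun}
\Gamma_\beta(\phi)=\oint\frac{\beta\cdot T\phi}{Q_n},\qquad\Gamma_\beta(\theta\phi)=-\theta\,\Gamma_\beta(\phi)\qquad\bigl(\beta\in\rH^*(X')[x],\ \phi\in R_n\bigr).
\end{equation}

\section{Hitchin-type moduli spaces}\label{s:Hitchin}

\subsection{A stratification}
Let $\cA^\diamond\to\cA$ classify decompositions $\nu^*D_a=D'+\sigma D'$ with $D'\cap\sigma D'=\varnothing$. It is \'etale and surjective. Let $\cQ'$ be the summand of $\coker(a)$ supported on $D'$. The resulting map from $\cA^\diamond$ to the stack $\Coh_d(X')$ of torsion sheaves of length $d$ is smooth \cite[proof of Proposition 8.12]{FYZ}.

\begin{lemma}\label{l:chart}
The open substack of $\cM\times_\cA\cA^\diamond$ on which $t$ is a subbundle along $D'$ is isomorphic to the vector bundle of rank $kd$ over $\cA^\diamond\times\Bun_k$ that classifies maps $\varphi\colon\cN\to\cQ'$ with $\cN\in\Bun_k$. Along the zero section, $\cF$ is the orthogonal sum of $\cN$ and a Hermitian bundle $\cG$ depending only on $(\cE,a,D')$.
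\end{lemma}

\begin{proof}
Let $U=X'-\sigma D'$. A Hermitian bundle on $X'$ is the same as a vector bundle on $U$ with a Hermitian structure over $U\cap\sigma U$. Likewise $t$ is the same as a pair of maps $t\colon\cE\to\cF$ and $t^\dagger\colon\cF\to\cE^\dagger$ over $U$ that are adjoint over $U\cap\sigma U$.

Given $(\cF,t)$, put $\cN=\coker(t)$ on $U$. Over $U\cap\sigma U$ it is the orthogonal complement of $\cE$, so it defines a point of $\Bun_k$. The map $t^\dagger$ induces $\varphi\colon\cN\to\cQ'$, and $\cF|_U=\cE^\dagger\times_{\cQ'}\cN$. Conversely, for any $(\cN,\varphi)$ this fiber product is an extension of $\cN$ by $\cE$, and it is canonically $\cE\oplus\cN$ over $U\cap\sigma U$. The two constructions are inverse to each other.
\end{proof}

Let $\cA^\circ\subset\cA$ be the dense open substack where $D_a$ is multiplicity-free. We shift the perverse $t$-structure on $\cA$ so that local systems in degree $0$ are perverse.

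\begin{prop}\label{p:support}
Each $R^jf_!\Ql$ is a local system on $\cA^\circ$, and ${}^p\rH^j(Rf_!\Ql)$ is its middle extension.
\end{prop}

\begin{proof}
We work over $\cA^\diamond$. At a geometric point of $\cM$, let $\cE'$ be the saturation of $\cE$ in $\cF$ along $D'$ only. The map $t^\dagger$ embeds $\cE'/\cE$ in $\cQ'$. Stratify $\cM$ by the length $i\in\{0,\dots,d\}$ of $\cE'/\cE$.

Let $\pi_i\colon\Sub_i\to\cA^\diamond$ classify subsheaves of length $i$ of $\cQ'$. Such a subsheaf is isotropic, so it defines a bundle $\cE'\supset\cE$ to which $a$ extends. The stack of triples $(\cE',\cF,t'\colon\cE'\to\cF)$ is proper over $\cM$, and its image is the union of the strata with index at least $i$. Over the $i^{\rm th}$ stratum it is bijective on geometric points, hence a universal homeomorphism. The preimage of that stratum is the locus where $t'$ is a subbundle along $D'$. By Lemma \ref{l:chart} for $\cE'$, it is a vector bundle of rank $k(d-i)$ over $\Sub_i\times\Bun_k$. Thus $Rf_!\Ql$ is a successive extension of the complexes
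\[
R\Gamma_c(\Bun_k)\otimes R\pi_{i*}\Ql[-2k(d-i)],\qquad0\le i\le d .
\]

The first factor is bounded above and finite-dimensional in each degree. The second is a smooth pullback of the $S_i\times S_{d-i}$-invariants of Laumon's Springer sheaf on $\Coh_d(X')$. So it is the middle extension of a local system on the multiplicity-free locus (\cite{Lau}; see \cite[\S3.2]{FYZ}). By the long exact sequences, every geometric composition factor of ${}^p\rH^j(Rf_!\Ql)$ is such a middle extension. The proposition follows.
\end{proof}

\subsection{Generic fibers}\label{ss:generic}
Let $(\cE,a)$ be a geometric point of $\cA^\circ$. Choose $y_1,\dots,y_d\in X'$ with $D_a=\sum\nu(y_i)$. For $y\in\nu^{-1}(D_a)$, we can write formally near $\nu(y)$
\[
\cE=\cE_1\perp\cO v,\qquad\cF=\cE_1\perp\cB .
\]
Here $\cE_1$ is unimodular of rank $m-1$, the norm $\langle v,v\rangle=\varpi$ is a uniformizer, and $\cB$ has rank $k+1$. The fibers $\cB_y$ and $\cB_{\sigma y}$ are dual to each other. The values $v_y$ and $v_{\sigma y}$ of $t(v)$ pair to zero, and they never vanish together because $\varpi$ has a simple zero.

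Let $\cM_y\subset\cM_a$ be the zero locus of $v_y$. Since $\cM_y\cap\cM_{\sigma y}=\varnothing$, the charts of Lemma \ref{l:chart} for the $2^d$ choices of $D'$ cover $\cM_a$. In such a chart, near $y\in D'$, we have
\begin{equation}\label{eq:local}
t^\dagger=\mathrm{id}_{\cE_1}\oplus(\varpi,\varphi),\qquad\text{and hence}\qquad\cM_{\sigma y}=\{\varphi_y=0\},
\end{equation}
where $\varphi$ has been lifted to a local linear form on $\cN$. So $f$ is smooth over $\cA^\circ$ of relative dimension
\[
N_0=k^2(g-1)+kd,
\]
and the $\cM_y$ are smooth of codimension $k$ and meet transversally. The same holds in families.

For $J\subset\nu^{-1}(D_a)$ with $J\cap\sigma J=\varnothing$, let $\cM_J=\bigcap_{y\in J}\cM_y$, with class $\delta_J=\prod_{y\in J}\delta_y$. Then $\cM_J$ is the fiber of $f$ attached to the bundle $\cE_J\supset\cE$ obtained by adjoining $v/\varpi$ at each $y\in J$. The invariant $d$ of $\cE_J$ is $d-|J|$. Put
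\[
\tau_i=\tfrac12\bigl(\delta_{y_i}-(-1)^k\delta_{\sigma y_i}\bigr),\qquad\tau_I=\prod_{i\in I}\tau_i\quad\bigl(I\subset\{1,\dots,d\}\bigr).
\]
Under changes of $(y_1,\dots,y_d)$, the $\tau_I$ with $|I|=i$ transform like the standard basis of the representation $V_i$ in \eqref{eq:V}. We identify them with this basis.

\begin{lemma}\label{l:chern}
\begin{enumerate}
\item On $\cM_a$ we have $c_k(\cF_y)=\delta_y+(-1)^k\delta_{\sigma y}$. If $k$ is odd, then $\tau_i=\delta_{y_i}=\delta_{\sigma y_i}$ and $\tau_i^2=0$.
\item On $X'\times\cM_a$ we have $C_j=0$ for $j>k+1$. Moreover $C_{k+1}=0$ if $k$ is even, and $C_{k+1}=2\xi\sum_i\tau_i$ if $k$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $c_k(\cF_y)=c_k(\cB_y)$. It suffices to prove the identity on the smooth stack of triples $(\cB,v,v')$, where $\cB$ has rank $k+1$, and $v\in\cB$ and $v'\in\cB^*$ pair to zero and are not both zero. The open substack $\{v'\ne0\}$ has the cohomology of $B\GL_k$, and on it $c_k(\cB)=c_k(\ker v')=[v=0]$ is non-zero. So $c_k(\cB)-[v=0]$ is a multiple of the class of the irreducible substack $\{v'=0\}$. The same computation on $\{v\ne0\}$ shows that the multiple is $(-1)^k$. If $k$ is odd, then $c_k(\cF_y)=0$ because $B_k\subset\rH^1(X')$. Hence $\tau_i^2=\delta_{y_i}\delta_{\sigma y_i}=0$.

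(2) On the bundle of lines in $\cE$ over $X'\times\cM_a$, the map $t$ is a section of $\cF(1)$. By \eqref{eq:local} it vanishes transversally along $\coprod_y\{\ker a_y\}\times\cM_y$, where $\cO(1)$ is trivial. Multiply its Euler class by powers of $c_1(\cO(1))$ and push forward. This gives $c_{k+1}(\cF-\cE)=\xi\sum_y\delta_y$, and $c_j(\cF-\cE)=0$ for $j>k+1$. Since $c(\cE)=1-d\xi$, we get $c_j(\cF)=0$ for $j>k+1$ and
\[
c_{k+1}(\cF)=\xi\sum_{i=1}^d\bigl(\delta_{y_i}+\delta_{\sigma y_i}-c_k(\cF_{y_i})\bigr).
\]
Now apply (1).
\end{proof}

Put $H=(R_k\oplus\theta R_k)\otimes V$ if $k\ge1$, and $H=V$ if $k=0$. We place $V_i$ in degree $2ki$ and let $\sF$ act on it by $q^{ki}$.

\begin{prop}\label{p:basis}
Pullback from $\Bun_n$ and cup product give an isomorphism $H\cong\rH^*(\cM_a)$.
\end{prop}

\begin{proof}
For $J\subset\{y_1,\dots,y_d\}$, let $\cM_J^\circ$ be the complement in $\cM_J$ of the $\cM_{y_i}$ with $y_i\notin J$. By Lemma \ref{l:chart} it is a vector bundle over $\Bun_k$, and $\cF=\cG\perp\cN$ along the zero section. Here $\cG$ is a fixed bundle of degree $0$, so $c(\cF)=c(\cN)$. By \eqref{eq:AB} for $\Bun_k$, the algebra $R_k\oplus\theta R_k$ (or $R_0$ if $k=0$) restricts isomorphically onto $\rH^*(\cM_J^\circ)$.

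Add the strata $\cM_J^\circ$ one at a time, in order of increasing $|J|$. By induction the Gysin sequences are short exact, and the $\delta_J$ form a basis of $\rH^*(\cM_a)$ over this algebra. So do the $\tau_I$, because $\tau_i=\delta_{y_i}-\frac12c_k(\cF_{y_i})$ and $c_k(\cF_{y_i})\in R_k$.
\end{proof}

\section{Hecke operators and the trace formula}\label{s:Hecke}

In this section and the next, $\bb=(1,\dots,1)$.

\subsection{The action on a generic fiber}
We keep the setting of \S\ref{ss:generic}. Let $Y$ be the fiber of $\Hk^{(1)}_\cM$ over $(\cE,a)$. For $i=0,1$ let $G_i=\Hk^{(1)}\times_{p_i,\Bun_n}\cM_a$, a $\mathbf P^{n-1}$-bundle over $X'\times\cM_a$. Then $Y$ is the zero locus of a section of $\cE^*\otimes\cP$ on $G_0$, and also of a section of $\cE^*\otimes\cL$ on $G_1$.

The fibers of $(x',p_0)\colon Y\to X'\times\cM_a$ are $\mathbf P^{k-1}$, except over the loci $\{y\}\times\cM_y$. These have codimension $k+1$, and over them the fibers are $\mathbf P^k$. So $Y$ has the expected dimension $N_0+k$. Hence both sections are regular, and both localized Euler classes equal $[Y]$. Let $\iota\colon Y\to G_0$ be the inclusion.

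\begin{lemma}\label{l:Hecke}
In $\rH^*(G_0)$ we have
\[
\iota_*\bigl(p_1^*\delta_J\cap[Y]\bigr)=x^{m-1}\Bigl(\bigl(x+(d-2|J|)\xi\bigr)\delta_J+\xi\,Q_k\sum_{y\in J}\delta_{J-y}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $Y_J$ be the analogue of $Y$ for $\cE_J$. It is the zero locus of a regular section of $\cE_J^*\otimes\cP$ on $G_0|_{\cM_J}$, so
\begin{equation}\label{eq:YJ}
\iota_*[Y_J]=x^{m-1}\bigl(x+(d-|J|)\xi\bigr)\delta_J .
\end{equation}

Inside $G_1|_{\cM_J}$, the substack $p_1^{-1}(\cM_J)$ agrees with $Y_J$ where $\sigma x'\notin J$. Near $\sigma x'=y\in J$, let $s_1,\dots,s_m$ be the equations of $Y_J$ given by a basis of $\cE_1$ and by $v/\varpi$. The equations of $p_1^{-1}(\cM_J)$ are then $s_1,\dots,s_{m-1},\varpi s_m$. Therefore
\[
p_1^*\delta_J\cap[Y]=[Y_J]+\sum_{y\in J}[\Sigma_y],
\]
where $\Sigma_y=\{\varpi=s_1=\dots=s_{m-1}=0\}$ is a $\mathbf P^k$-bundle over $\cM_J$.

On the dense open part of $\Sigma_y$ where $s_m\ne0$, we have $v/\varpi\notin\cF_0$ and $\cF_1=\cF_0+\cO\cdot v/\varpi$ near $y$. Dually, $\cP$ is the quotient of $\cF_0|_{\sigma y}$ defined by the linear form $v_y$. Conversely, this form kills $\cE|_{\sigma y}$, so it gives a point of $\Sigma_y$ for every $\cF_0\in\cM_{J-y}-\cM_J$. Thus $\iota(\Sigma_y)$ is the closure of the section defined by $v_y$ in the bundle $\mathbf P$ of rank one quotients of $\cB_{\sigma y}$ over $\cM_{J-y}$. The class of $\mathbf P$ in $G_0$ is $\xi x^{m-1}\delta_{J-y}$.

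Let $\cH\subset\cB_{\sigma y}$ be the universal hyperplane on $\mathbf P$, so that $c_k(\cH^*)=Q_k$. The section $v_y$ of $\cH^*$ vanishes on the union of $\iota(\Sigma_y)$ and $\mathbf P|_{\cM_J}$, and both have codimension $k$. It is transversal along the first where $v_y\ne0$. It is transversal along the second where $v_{\sigma y}\notin\cH$: there $v_{\sigma y}^\perp\to\cH^*$ is an isomorphism, and $v_y$ is a transversal section of $v_{\sigma y}^\perp$ by \eqref{eq:local}. Hence
\[
\iota_*[\Sigma_y]=\xi x^{m-1}\bigl(Q_k\,\delta_{J-y}-\delta_J\bigr).
\]
Summing over $y$ and adding \eqref{eq:YJ} proves the lemma.
\end{proof}

Define operators on $V$, commuting with $W_d$, as follows. Put $\hh\tau_I=(2|I|-d)\tau_I$. If $k$ is even, put $\ee=\ff=0$. If $k$ is odd, put
\[
\ee\tau_I=\sum_{i\notin I}\tau_{I\cup\{i\}},\qquad\ff\tau_I=\sum_{i\in I}\tau_{I-\{i\}} .
\]
For odd $k$, $(\ee,\hh,\ff)$ is an $\mathfrak{sl}_2$-triple. By Lemma \ref{l:chern}, $C_{k+1}$ acts on $\rH^*(X')\otimes H$ as $2\xi\ee$, and $R_n$ acts on $H$ through $R_k[\ee]$.

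\begin{prop}\label{p:Hecke}
For $\beta\in\rH^*(X')[x]$, the operator $\Gamma_\beta$ on $H$ anticommutes with $\theta$, and
\begin{equation}\label{eq:GammaH}
\Gamma_\beta(\phi\otimes\tau)=\oint\beta\cdot T\phi\cdot\frac{x-\xi\hh+\xi Q_k\ff}{xQ_k+2\xi\ee}\,\tau\qquad(\phi\in R_k,\ \tau\in V).
\end{equation}
\end{prop}

The order of the operators in the fraction is irrelevant, since $\xi^2=0$.

\begin{proof}
The first assertion holds because $p_1^*\theta=-p_0^*\theta$. Expanding $\tau_I$ in the $\delta_J$ and applying Lemma \ref{l:Hecke} gives
\[
\iota_*(p_1^*\tau_I\cap[Y])=x^{m-1}(x-\xi\hh+\xi Q_k\ff)\tau_I ,
\]
because each $\tau_{I-\{i\}}$ occurs with the factor $\frac12(1-(-1)^k)$. Pushforward from $G_0$ to $\cM_a$ is $\oint(-)/Q_n$. By Lemma \ref{l:chern}, $Q_n=x^{m-1}(xQ_k+2\xi\ee)$.
\end{proof}

\subsection{Passage to all non-singular fibers}
Put $S=\rH^*((X')^r)[x_1,\dots,x_r]$, with $x_i$ standing for $c_1(\cP_i)$. As $\Hk^\bb$ is an iterated projective bundle over $(X')^r\times\Bun_n$, its cohomology is a quotient of $S\otimes\rH^*(\Bun_n)$, where we use $p_0^*$ on the second factor. By \eqref{eq:compose} and Proposition \ref{p:Hecke}, every $\Gamma_\alpha$ is therefore an endomorphism of $H$ that commutes with $W_d$ and does not depend on $(\cE,a,y_1,\dots,y_d)$.

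\begin{prop}\label{p:trace}
Suppose that $\Psi_\alpha(w)=\Str(w\sF^{-1}\Gamma_\alpha,H)$ converges absolutely for each $w\in W_d$. Then for every $(\cE,a)\in\cA(\F_q)$ the series \eqref{eq:vol} converges absolutely, and its sum is $q^{N_0}\Theta_a(\Psi_\alpha)$.
\end{prop}

\begin{proof}
The classes in Proposition \ref{p:basis} are defined globally over the $W_d$-torsor of tuples $(y_i)$ on $\cA^\circ$. Pairing with them identifies $R^jf_!\Ql|_{\cA^\circ}$ with the local system attached to the dual of $H^{2N_0-j}$. On this dual, Frobenius and ${}_c\Gamma_\alpha$ act by the transposes of $q^{N_0}\sF^{-1}$ and $\Gamma_\alpha$. Middle extension is fully faithful and commutes with smooth pullback. So Proposition \ref{p:support} gives
\[
{}^p\rH^j(Rf_!\Ql)=\bigoplus_\rho\mathrm{Hom}_{W_d}\bigl(\rho,(H^{2N_0-j})^*\bigr)\otimes\Spr[\rho]|_\cA ,
\]
where $\rho$ runs over the irreducible representations, and ${}_c\Gamma_\alpha$ acts on the first factors only.

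The stalk of this sheaf in degree $l$ is pure of weight $j+l$, and it vanishes for $l$ outside a range independent of $j$. Hence the spectral sequence from these stalks to $\rH_c^*(\cM_a)$ degenerates. Taking traces gives the result, since all representations of $W_d$ are self-dual.
\end{proof}

\part{The comparison}

\section{Traces as residues}\label{s:res}

Let $S'=S[x_1^{-1},\dots,x_r^{-1}]$, and let $\mathfrak n$ be the nilpotent ideal generated by $\rH^{>0}((X')^r)$. From now on $\oint$ takes the coefficient of $(x_1\cdots x_r)^{-1}$ and integrates over $(X')^r$. Let $T_i$ be the $S$-linear translation \eqref{eq:T} at the $i^{\rm th}$ leg. Put $T_{<i}=T_1\cdots T_{i-1}$ and $\mathbf T=T_1\cdots T_r$. We write $\bx$ and $\bxi$ for the diagonal matrices with entries $x_i$ and $\xi_i$.

\subsection{A fixed point formula}
Let $R$ be the subalgebra of $R_n$ generated by some of the $u_{j,\zeta}$. For such a generator $u$, put $c_u=c_{j,\zeta}$ and $u^\sharp=\mathbf Tu-u\in S$. Call $|\zeta|$ the \emph{weight} of $u$, and extend this additively to monomials. Define a homomorphism $\ev\colon R\to S$ by
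\[
\ev(u)=u^\sharp/(c_u-1),\qquad\text{so that}\qquad\ev\circ\mathbf T=\ev\circ\,\sF .
\]
Here $\ev$ is extended $S'$-linearly. This substitution is closely related to the phantom tautological ring of \cite{FYZ3}.

Call a power series $G$ in the generators, with coefficients in $S'$, \emph{tame} if there is a constant $c$ such that every monomial of weight $e$ has its coefficient in $\rH^{\ge e-c}((X')^r)[x_1^{\pm1},\dots,x_r^{\pm1}]$. Tame series form a ring. If each $u$ is replaced by a multiple of $u^\sharp$, a term with $l$ factors lands in $\rH^{\ge2l-c}$, so all but finitely many terms vanish. Thus $\ev$ extends to a homomorphism on tame series.

Each $u_{j,\zeta}$ enters the Chern classes at the $i^{\rm th}$ leg multiplied by $\zeta_i$. Moreover $T_{<i}Q_j(x_i)\equiv x_i^j$ modulo $\mathfrak n$ and the generators. So the expansion of $1/T_{<i}Q_j(x_i)$ in powers of $x_i^{-1}$ is tame.

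\begin{lemma}\label{l:fixed}
Let $G$ be tame, and consider the operator $\phi\mapsto\sF^{-1}\oint G\cdot\mathbf T\phi$. The alternating sum of its diagonal entries in the monomial basis of $R$ converges absolutely to
\[
\prod_u\bigl(1-c_u^{-1}\bigr)^{-(-1)^{|u|}}\cdot\oint\ev(G).
\]
\end{lemma}

\begin{proof}
The diagonal entries coming from one term of $G$ are multiples of the value of that term at $u=u^\sharp$. So only finitely many terms matter, and we may assume that $G$ is a monomial. Before applying $\oint$, the sum factors over the generators. Write $c=c_u$.

If $u$ is even and $G=u^l$, the factor is
\[
\sum_j\binom jl(u^\sharp)^lc^{-j}=(1-c^{-1})^{-1}\ev(u)^l .
\]
If $u$ is odd and $G=1$, the factor is $1-c^{-1}$. If $u$ is odd and $G=u$, then $u\cdot\mathbf Tu=-u^\sharp u$, and the factor is $c^{-1}u^\sharp=(1-c^{-1})\ev(u)$.
\end{proof}

Let $\vec Q_j\in S^r$ be the column vector with entries $Q_{j,i}=\ev(T_{<i}Q_j(x_i))$, and put $\sL_j=\prod_{l=1}^jL(l,\eta^l)$. Fix $\alpha\in S$ of degree $2N$. For $k<j\le n$ define
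\begin{equation}\label{eq:Pij}
\Pi_j(\lambda)=\sL_j\oint\frac{\alpha\,\det(\bx)^{j-k-1}\det(\bx+\lambda\bxi)}{Q_{j,1}\cdots Q_{j,r}} .
\end{equation}
By \eqref{eq:compose} and \eqref{eq:GammaBun}, the operator $\Gamma_{\alpha\eu_\lambda}$ acts on $R_n$ by $\phi\mapsto\oint\alpha\eu_\lambda\mathbf T\phi/\prod_iT_{<i}Q_n(x_i)$. It commutes with $\theta$, since $r$ is even. So Lemma \ref{l:fixed} gives
\[
\Pi_\alpha=\Pi_n .
\]

\subsection{Raising the rank}
For $B\subset B_j$ let $\Xi_{j,B}$ be the $r\times r$ matrix with entries
\[
(\Xi_{j,B})_{il}=2\sum_{\zeta\in B}\Bigl(\frac1{c_{j,\zeta}-1}+\mathbf 1_{l<i}\Bigr)\zeta_i\,\zeta^\vee_l\ \in\ \rH^2((X')^r),
\]
and put $\Xi_j=\Xi_{j,B_j}$.

\begin{lemma}\label{l:Xi}
\begin{enumerate}
\item We have $\vec Q_0=(1,\dots,1)^{\rm t}$ and $\vec Q_j=(\bx+\Xi_j)\vec Q_{j-1}$. The K\"unneth component of $C_j$ along $\zeta$ contributes the summand $\Xi_{j,\{\zeta\}}\vec Q_{j-1}$.
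\item With $Z=Z_{j,B}$ as in \eqref{eq:Z}, we have the polynomial identity
\[
Z(0)\det(\bx+\Xi_{j,B})=\prod_{i=1}^r(x_i+\xi_i\partial_s)\,Z(s)\Big|_{s=0}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $C_j=\sum_\zeta\zeta K_\zeta$, and put $K^{(i)}=\ev(T_1\cdots T_iK_\zeta)$. By \eqref{eq:TC}, $K^{(i)}-K^{(i-1)}=2\zeta_i^\vee Q_{j-1,i}$. Since $\ev\circ\mathbf T=\ev\circ\,\sF$, we also have $K^{(r)}=c_{j,\zeta}K^{(0)}$. Solving these equations shows that $\zeta_iK^{(i-1)}$ is the $i^{\rm th}$ entry of $\Xi_{j,\{\zeta\}}\vec Q_{j-1}$. Now use $Q_j=xQ_{j-1}+C_j$.

(2) We must show that the principal minor indexed by $I$ equals $(\partial_s^{|I|}Z/Z)(0)\prod_{i\in I}\xi_i$. Put $\beta_\zeta(s)=1/(c_{j,\zeta}q^{2s}-1)$. Then
\[
\partial_s\log Z=2\sum_\zeta(-1)^{|\zeta|}\beta_\zeta,\qquad\partial_s\beta_\zeta=-2\beta_\zeta(\beta_\zeta+1).
\]
Let $\pi$ be a cyclic permutation of a set $I$ with $l$ elements. In the product of the entries $(i,\pi i)$, only the terms with the same $\zeta$ in every factor survive. Since $\zeta^\vee\zeta=\xi$ and $\zeta\zeta^\vee=(-1)^{|\zeta|}\xi$, this product times the sign of $\pi$ is
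\[
2\sum_\zeta(-1)^{|\zeta|}\cdot(-2)^{l-1}\prod_{i\in I}\bigl(\beta_\zeta(0)+\mathbf 1_{\pi i<i}\bigr)\cdot\prod_{i\in I}\xi_i .
\]
Inserting a new largest element into a cycle replaces one factor $\beta_\zeta$ or $\beta_\zeta+1$ by $\beta_\zeta(\beta_\zeta+1)$. By induction on $l$, the sum over all cyclic $\pi$ is therefore $(\partial_s^l\log Z)(0)\prod_{i\in I}\xi_i$. The minor is the sum, over all partitions of $I$, of products of these quantities. Fa\`a di Bruno's formula for $Z=\exp(\log Z)$ finishes the proof.
\end{proof}

The next lemma is a variant of the transformation law for Grothendieck residues.

\begin{lemma}\label{l:transform}
Let $A$ and $A'$ be $r\times r$ matrices over the even part of $S$, with $A\equiv\bx$ and $A'\equiv0$ modulo $\mathfrak n$. Let $v$ be a vector over the even part of $S'$. Suppose that $Av$ and $A'v$ have entries in $S$, and that $(Av)_i$ is a power of $x_i$ modulo $\mathfrak n$. Then for all $\beta\in S$,
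\[
\oint\frac{\beta\det(A+A')}{\prod_i((A+A')v)_i}=\oint\frac{\beta\det A}{\prod_i(Av)_i}.
\]
\end{lemma}

\begin{proof}
For a scalar parameter $z$, put $A_z=A+zA'$, $h=A_zv$ and $K=A'\,\mathrm{adj}(A_z)$. The entries of $h$ and $K$ lie in $S[z]$, and $h_i^{-1}\in S[z,x_i^{-1}]$. We have $\frac d{dz}\det A_z=\Tr K$ and $\det(A_z)\frac{dh}{dz}=Kh$. Therefore
\[
\frac d{dz}\,\frac{\det A_z}{h_1\cdots h_r}=-\sum_{i\ne l}\frac{K_{il}\,h_l}{h_i\cdot h_1\cdots h_r}.
\]
In the term $(i,l)$ the factor $h_l$ cancels, so no negative power of $x_l$ occurs. Its product with $\beta$ is thus killed by $\oint$.
\end{proof}

\subsection{Descent to rank $k$}
We define a subalgebra $R'$ of $R_{k+1}$ and a polynomial $Q'$. If $k$ is even, let $R'=R_k$ and $Q'=xQ_k$. If $k$ is odd, let $2e\in R_{k+1}$ be the K\"unneth component of $C_{k+1}$ along $\xi$, and let
\[
R'=R_k[e]=R_k[u_{k+1,\xi}],\qquad Q'=xQ_k+2\xi e .
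\]
In that case $\sF e=q^ke$, and $Te=e+Q_k$ by \eqref{eq:TC}. For a scalar $\lambda$, define one-leg operators on $R'$ by
\begin{equation}\label{eq:Gammalambda}
\Gamma^\lambda_\beta(\phi)=\oint\frac{\beta\,(x+\lambda\xi)\,T\phi}{Q'} .
\end{equation}
Extend the definition to $\alpha\in S$ by \eqref{eq:compose}, and put $\Pi'(\lambda)=\Str(\sF^{-1}\Gamma_\alpha^\lambda,R')$.

For a function $Z(s)$ and a polynomial $\Pi$, write $(Z*\Pi)(\lambda)=\Pi(\lambda+\partial_s)Z(s)|_{s=0}$. By the Leibniz rule, $Z*(Z'*\Pi)=(ZZ')*\Pi$. Set
\[
\Pi^{\red}_\alpha=(Z_{k+1}\cdots Z_n)*\Pi_\alpha .
\]

\begin{prop}\label{p:descent}
We have $\Pi_\alpha^{\red}(\lambda)=\Pi'(\lambda)$ if $k$ is even, and $\Pi_\alpha^{\red}(\lambda)=\Pi'(\lambda)-q^{-k}\Pi'(\lambda-2)$ if $k$ is odd.
\end{prop}

\begin{proof}
Let $j\ge k+2$. Since $x_i(x_i+(\lambda+\partial_s)\xi_i)=(x_i+\lambda\xi_i)(x_i+\xi_i\partial_s)$, Lemma \ref{l:Xi}(2) gives
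\[
(Z_j*\Pi_j)(\lambda)=\sL_{j-1}\oint\frac{\alpha\det(\bx)^{j-k-2}\det(\bx+\lambda\bxi)\det(\bx+\Xi_j)}{Q_{j,1}\cdots Q_{j,r}} .
\]
Apply Lemma \ref{l:transform} with $A=\bx$, $A'=\Xi_j$ and $v=\vec Q_{j-1}$. By Lemma \ref{l:Xi}(1), the right side equals $\Pi_{j-1}(\lambda)$. Hence $\Pi_\alpha^{\red}=Z_{k+1}*\Pi_{k+1}$.

Split $B_{k+1}$ into $B_{k+1}\cap\{\xi\}$ and its complement, and write accordingly $\Xi_{k+1}=\Xi'+\Xi''$ and $Z_{k+1}=Z'Z''$. Thus $Z'=1$ for even $k$, and $Z'=1-q^{-k-2s}$ for odd $k$. The series $1/T_{<i}Q'(x_i)$ is tame, for the same reason as before. By Lemmas \ref{l:fixed} and \ref{l:Xi},
\[
\Pi'(\lambda)=\frac{\sL_k}{Z'(0)}\oint\frac{\alpha\det(\bx+\lambda\bxi)}{\prod_i\bigl((\bx+\Xi')\vec Q_k\bigr)_i},\qquad
(Z''*\Pi_{k+1})(\lambda)=\frac{\sL_k}{Z'(0)}\oint\frac{\alpha\det(\bx+\lambda\bxi+\Xi'')}{\prod_iQ_{k+1,i}} .
\]
Take $A=\bx+\lambda\bxi$, $A'=\Xi''$ and $v=A^{-1}(\bx+\Xi')\vec Q_k$. The $l^{\rm th}$ row of $\Xi'$ is divisible by $\xi_l$, so $v_l\equiv Q_{k,l}$ modulo $\xi_l$. The $l^{\rm th}$ column of $\Xi''$ is killed by $\xi_l$, because $\zeta^\vee$ has positive degree for $\zeta\ne\xi$. So $A'v=\Xi''\vec Q_k$ has entries in $S$, and $(A+A')v=\vec Q_{k+1}$. Lemma \ref{l:transform} now gives $Z''*\Pi_{k+1}=\Pi'$. Therefore $\Pi_\alpha^{\red}=Z'*\Pi'$, which is the assertion.
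\end{proof}

\section{Matching of traces}

\subsection{The generic fiber}

\begin{prop}\label{p:match}
Let $\bb=(1,\dots,1)$, let $\alpha\in S$ have degree $2N$, and let $w\in W_d$. Then
\[
\Str(w\sF^{-1}\Gamma_\alpha,R_k\otimes V)=\sum_{i=0}^dq^{-ki}\,\Pi_\alpha^{\red}(d-2i)\Tr(w,V_i).
\]
\end{prop}

\begin{proof}
If $k$ is even, the operator \eqref{eq:GammaH} acts on $R_k\otimes V_i$ as $\Gamma_\beta^{d-2i}\otimes1$. We conclude by Proposition \ref{p:descent}.

Let $k$ be odd. Formula \eqref{eq:GammaH} defines operators on $R_k\otimes M$ for every $\mathfrak{sl}_2$-module $M$, functorially in $M$. Let $M(\lambda)=\Ql[e]$ be the Verma module of lowest weight $-\lambda$:
\[
\ee\,e^j=e^{j+1},\qquad\hh\,e^j=(2j-\lambda)e^j,\qquad\ff\,e^j=j(\lambda-j+1)e^{j-1}.
\]
We claim that on $R_k\otimes M(\lambda)=R'$ the operator \eqref{eq:GammaH} is $\Gamma^\lambda_\beta$. Modulo $Q'$ we have $xQ_k\equiv-2\xi e$, and so $\xi xQ_k\equiv0$. Since $k$ is odd, $\xi C_k=0$, so that $\xi Q_k$ is divisible by $x$. Hence $\xi Q_k^2\equiv0$ and $xQ_k^3\equiv0$. The binomial theorem now gives
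\begin{align*}
(x+\lambda\xi)(e+Q_k)^j&\equiv\bigl(x+(\lambda-2j)\xi\bigr)e^j+j(\lambda-j+1)\,\xi Q_k\,e^{j-1}\\
&=(x-\xi\hh+\xi Q_k\ff)\,e^j\pmod{Q'}.
\end{align*}
Multiples of $Q'$ in the numerator do not contribute to \eqref{eq:Gammalambda}, and the claim follows.

As $W_d$ commutes with $\mathfrak{sl}_2$, it remains to compute the trace of $\sF^{-1}\Gamma_\alpha$ on $R_k\otimes M$ for an irreducible $\mathfrak{sl}_2$-submodule $M\subset V$. Such an $M$ has one line in each of $V_i,\dots,V_{d-i}$, for some $i\le d/2$. It is the quotient of $M(d-2i)$ by $M(2i-d-2)$, where $\sF$ acts on the two generators by $q^{ki}$ and $q^{k(d-i+1)}$. So the trace is
\[
q^{-ki}\Pi'(d-2i)-q^{-k(d-i+1)}\Pi'(2i-d-2)=\sum_{j=i}^{d-i}q^{-kj}\,\Pi_\alpha^{\red}(d-2j),
\]
by Proposition \ref{p:descent}. Summing over $M$ gives the proposition.
\end{proof}

\subsection{Proof of the main theorem}
By Lemma \ref{l:reduce} we may assume that $\bb=(1,\dots,1)$, with $r$ even.

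Lift $\alpha$ to $\alpha_0+\theta\alpha_1$ with $\alpha_0,\alpha_1\in S\otimes R_n$; when $k=0$ we take $\alpha_0=1$ and $\alpha_1=0$. The operator of $\theta\alpha_1$ interchanges $R_n$ with $\theta R_n$, and $R_k\otimes V$ with $\theta R_k\otimes V$. So it contributes neither to $\Pi_\alpha$ nor to $\Psi_\alpha$. The operator of $\alpha_0$ commutes with $\theta$. On $R_n$ it has the form considered in Lemma \ref{l:fixed}, and by \eqref{eq:GammaH} it acts on $R_k\otimes V$ by a finite matrix of such operators. Hence $\Pi_\alpha$ and $\Psi_\alpha$ converge absolutely.

Let $u$ be a generator of $R_n$ and $\beta$ a class on $\Hk^\bb$. We have $\Gamma_{\beta\cdot p_r^*u}=\Gamma_\beta\circ u$ and $\Gamma_{p_0^*u\cdot\beta}=u\circ\Gamma_\beta$. Also $u\circ\sF^{-1}=c_u\sF^{-1}\circ u$, and $u$ commutes with $W_d$. By cyclicity of the supertrace, both $\Pi_\alpha$ and $\Psi_\alpha$ vanish when $\alpha$ is a multiple of
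\[
p_r^*u-c_u\,p_0^*u=(c_u-1)(\ev(u)-u).
\]
We may therefore replace $\alpha$ by $\ev(\alpha_0)\in S$.

Let $\kappa=2$ if $k\ge1$, and $\kappa=1$ if $k=0$. Then $\Psi_\alpha(w)$ is $\kappa$ times the trace in Proposition \ref{p:match}. Propositions \ref{p:trace} and \ref{p:Eis} give
\begin{align}
\vol(\cZ_\cE^\bb(a),\alpha)&=\kappa\,q^{N_0}\sum_{i=0}^dq^{-ki}\,\Pi^{\red}_\alpha(d-2i)\,\Theta_a(V_i)\notag\\
&=\kappa\,q^{N_0}\,\Pi_\alpha(\partial_s)\Biggl(\frac{q^{ds}\,\wt E_a(\cE,s+\frac k2)}{\prod_{j=k+1}^nL(j+2s,\eta^j)}\Biggr)\Bigg|_{s=0}.\label{eq:final}
\end{align}
By \eqref{eq:Etilde}, the function in parentheses is
\[
\chi(\det\cE)^{-1}\,q^{\frac{k-m}2\deg\cE+m^2(g-1)}\cdot q^{2m(g-1)s}\,E_a\bigl(\cE,s+\tfrac k2\bigr).
\]
Moving $q^{2m(g-1)s}$ past the operator turns $\Pi_\alpha(\partial_s)$ into $\frac12q^{-n^2(g-1)}P_\alpha(\partial_s)$, by \eqref{eq:PPi}. The total exponent of $q$ is
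\[
(k^2+m^2-n^2)(g-1)+kd+\tfrac{k-m}2\deg\cE=-\tfrac n2\deg\cE .
\]
So the volume is $\kappa/2$ times the right side of \eqref{eq:main}. This proves Theorem \ref{th:main}. \qed

\subsection{Products of characteristic classes}
We return to arbitrary $\bb$. Formula \eqref{eq:final} remains valid, since it is equivalent to Theorem \ref{th:main}.

At a leg of signature $(n-b,b)$, let $z_1,\dots,z_b$ be the Chern roots of $\cP$, and $z_{b+1},\dots,z_n$ those of $\cH$. Let
\[
\int_b\colon\Q[z_1,\dots,z_n]^{S_b\times S_{n-b}}\to\Q[z_1,\dots,z_n]^{S_n}
\]
be pushforward along the Grassmannian of rank $b$ quotients. Let $\gamma$ be a homogeneous element of the source, of degree $b(k-b)+1$. Put $\wt\gamma=\gamma\cdot(z_1\cdots z_b)^m$ and
\[
\epsilon(\gamma)=\int_b\wt\gamma\sum_{l\le b}z_l^{-1}\in\Q,\qquad\nabla_\gamma\phi=\int_b\wt\gamma\sum_{l\le b}\frac{\partial\phi}{\partial z_l}.
\]
Then $\nabla_\gamma$ is a degree-preserving derivation of $\Q[z_1,\dots,z_n]^{S_n}$. For $1\le j\le n$, let $\epsilon_j(\gamma)$ be its eigenvalue on the line of indecomposables of degree $j$. These are the eigenweights of \cite{FYZ3}.

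\begin{thm}\label{th:product}
Let $\alpha=\gamma_1\cdots\gamma_r$, where $\gamma_i$ is a class as above at the $i^{\rm th}$ leg. Then $\vol(\cZ^\bb_\cE(a),\alpha)$ is the value at $s=s_1=\dots=s_k=0$ of
\[
\kappa\,q^{N_0}\prod_{i=1}^r\Bigl(\epsilon(\gamma_i)\partial_s+\sum_{j=1}^k\epsilon_j(\gamma_i)\partial_{s_j}\Bigr)\Bigl(q^{ds}\,\wt E_a\bigl(\cE,s+\tfrac k2\bigr)\prod_{j=1}^kL(j+2s_j,\eta^j)\Bigr).
\]
\end{thm}

\begin{proof}
We compute $\Pi_\alpha$ by the triangularity argument of \cite{FYZ3}. One leg acts on $R_n$ by
\[
\phi\mapsto\int_{X'}\int_b\wt\gamma\Bigl(1+\lambda\xi\sum_{l\le b}z_l^{-1}\Bigr)p_1^*\phi .
\]
Here $p_1^*$ is the composite of the translations \eqref{eq:T} for $x=z_1,\dots,z_b$. So $p_1^*u_{j,\zeta}-u_{j,\zeta}$ equals $-2\zeta^\vee\sum_{l\le b}\partial\psi_j/\partial z_l$, up to terms of higher degree on $X'$.

Apply the operator to a monomial, and consider the terms in which $l$ factors are replaced by their increments. For $l=0$ we get multiplication by $\lambda\epsilon(\gamma)$, since $\cF$ has degree $0$. For $l\ge1$ the weight drops by at least $2l-2$. For $l=1$, up to terms of lower weight, a factor $u_{j,\zeta}$ is replaced by $-2\epsilon_j(\gamma)u_{j,\zeta}$ plus monomials with several factors. So the operators of all legs are triangular for one ordering of the monomials. The diagonal entry on a monomial with $l_j$ factors of the form $u_{j,\zeta}$ is $\lambda\epsilon(\gamma)-2\sum_jl_j\epsilon_j(\gamma)$. By \eqref{eq:Z},
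\[
\Pi_\alpha(\lambda)=\prod_{i=1}^r\Bigl(\epsilon(\gamma_i)\lambda+\sum_{j=1}^n\epsilon_j(\gamma_i)\partial_{s_j}\Bigr)\prod_{j=1}^nL(j+2s_j,\eta^j)\Big|_{s_1=\dots=s_n=0}.
\]

The elementary symmetric polynomials satisfy
\[
\partial e_j/\partial z_l=e_jz_l^{-1}-e_{j+1}z_l^{-2}+\dots\pm e_nz_l^{-(n-j+1)} .
\]
If $j>k$, each term becomes a polynomial after multiplication by $\wt\gamma$, and all but the first integrate to zero for degree reasons. Thus $\epsilon_j(\gamma)=\epsilon(\gamma)$ for $j>k$. When we substitute $\Pi_\alpha$ in \eqref{eq:final}, the variables $s,s_{k+1},\dots,s_n$ are therefore differentiated only along their diagonal. On that diagonal the $L$-factors with $j>k$ cancel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pure}]
If $k=0$, then $b=1$, $\gamma=1$ and $\epsilon(\gamma)=1$. Let $1\le b\le k$ and $\gamma=c_{k-b+1}(\cH^*)c_{k-b}(\cH^*)^{b-1}$.

A symmetric polynomial of degree at most $k$ is determined by its values on bundles $\cN\oplus\cO^m$ with $\cN$ of rank $k$. For such a bundle, $(z_1\cdots z_b)^m$ is the class of the Grassmannian of $\cN$, on which $c_{k-b+1}(\cH^*)=0$. Hence $\epsilon_j(\gamma)=0$ for $j\le k$.

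Next, $\epsilon(\gamma)$ is the integral of $\gamma\,c_b(\cP)^{m-1}c_{b-1}(\cP)$ over the Grassmannian on which $\cH$ and $\cP$ have ranks $(n-b,b)$. Cut successively by the top Chern classes $c_b(\cP)^{m-1}$, $c_{k-b+1}(\cH^*)$ and $c_{b-1}(\cP)$. This leads to the Grassmannians with ranks $(k-b+1,b)$, $(k-b+1,b-1)$ and $(k-b,b-1)$. On the last one, $c_{k-b}(\cH^*)^{b-1}$ is the class of a point. So $\epsilon(\gamma)=1$, and Theorem \ref{th:product} gives the result.
\end{proof}

\subsection{Arbitrary coweights}
A dominant coweight $\mu\in\mathbf Z^n$ of $\GL_n$ is the sum of its columns, which are coweights $(1^b,0^{n-b})$ or $(0^{n-b},(-1)^b)$. Their lengths $b$ add up to $\|\mu\|$, the sum of the absolute values of the entries of $\mu$.

Let $\boldsymbol\mu=(\mu_1,\dots,\mu_r)$ be non-zero dominant coweights with $\sum\|\mu_i\|$ even. Order the columns of each $\mu_i$, and let $\bb$ be the list of all their lengths. Let $\wt{\Hk}{}^{\boldsymbol\mu}\subset\Hk^\bb$ be the closed substack on which the positive columns of $\mu_i$ have a common leg $x_i'$ and its negative columns have the leg $\sigma x_i'$. This is the convolution resolution of the Hecke stack bounded by $\boldsymbol\mu$, and it is smooth and projective over $\Bun_n$. We define the special cycles $\cZ_\cE^{\boldsymbol\mu}(a)$, their volumes and the polynomials $P_\alpha$ on this resolution, as in \S\ref{ss:vol}. The virtual dimension is now
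\[
N=\sum_{i=1}^r\bigl(\langle2\rho,\mu_i\rangle+1-m\|\mu_i\|\bigr),
\]
where $2\rho$ is the sum of the positive roots. Each $P_\alpha$ still has degree at most $r$, because $\xi_i^2=0$.

\begin{cor}\label{c:coweights}
Let $1\le m<n$. For every $\boldsymbol\mu$, every $\alpha\in\rH^{2N}(\wt{\Hk}{}^{\boldsymbol\mu})(N)$ and every injective $a$, we have
\[
\vol(\cZ^{\boldsymbol\mu}_\cE(a),\alpha)=\frac{q^{-\frac n2\deg\cE}}{\chi(\det\cE)}\cdot P_\alpha(\partial_s)\,E_a(\cE,s)\Big|_{s=\frac{n-m}2}.
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{th:main} to the pushforward of $\alpha$ to $\Hk^\bb$, and use \eqref{eq:proj}.
\end{proof}

\end{document}
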